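\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\prt}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boundary layers thicker than Prandtl's]
{Boundary layers thicker than Prandtl's for the Navier-Stokes equations
with Navier and no-slip boundary conditions}
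\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Prandtl's scaling can fail in the energy norm, by a power
of the viscosity $\nu$, for smooth data in a smooth domain. The domain
is a periodic circular cylinder and the initial velocity is a rigid
rotation. For no-slip boundary conditions we construct an arbitrarily
small $C^\infty$ force, independent of $\nu$, such that along a sequence
of viscosities every Leray-Hopf solution dissipates at least
$\nu^{1/3+o(1)}$ of energy and departs from the smooth Euler solution by
at least $\nu^{1/6+o(1)}$ in $L^2$. Prandtl's theory predicts
$\nu^{1/2}$ and $\nu^{1/4}$. For Navier boundary conditions with friction
coefficient $\alpha=\nu^{-\beta}$, $1/2<\beta\le 2/3$, we prove that the
exponent in the known rate of convergence $(\nu\alpha)^{1/2}$ is optimal.
We also show, for each $p<\infty$, that with initial vorticity in $L^p$
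and a fixed smooth force the dissipation need not decay like any power
of $\nu$, whatever the value of $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\noindent Let $\Omega$ be the product of the unit disk with $\R/2\pi\Z$,
with cylindrical coordinates $(r,\theta,z)$ and boundary
$\Gamma=\{r=1\}$. We study the Navier-Stokes equations
\begin{equation}\label{e:NS}
 \prt_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \dv u=0,
 \qquad u(0)=u^0,
\end{equation}
for $0\le t\le1$, under the boundary conditions
\begin{equation}\label{e:BC}
 u\cdot\mathbf n=0,\qquad
 [2D(u)\mathbf n+\alpha u]_{\mathrm{tan}}=0\quad\text{on }\Gamma.
\end{equation}
Here $D(u)$ is the symmetric gradient, and the constant
$\alpha\in[0,\infty]$ may depend on $\nu$. Finite values give Navier
boundary conditions, and $\alpha=\infty$ stands for the no-slip
condition. We write $\ol u$ for the solution to the Euler equations with
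the same data, and
\[
 \cE(u,t)=2\nu\int_0^t\norm{D(u)}_{L^2(\Omega)}^2
\]
for the energy dissipated in the fluid. We ask how large $u-\ol u$ and
$\cE$ can be when $\nu$ is small.

For fixed $\alpha$ the answer is well understood. In the plane,
convergence of $u$ to $\ol u$ is proved in \cite{CMR} and \cite{LNP}.
Kelliher, in the paper \cite{K2006} from which we start, obtains a rate
for vorticity in Yudovich's class, and shows that the no-slip solution
is recovered as $\alpha\to\infty$ with $\nu$ fixed. For three dimensions
see \cite{IP} and \cite{IS}.

When the two limits are taken together and $\ol u$ is smooth, the energy
method gives
\begin{equation}\label{e:Upper}
 \norm{u(t)-\ol u(t)}_{L^2}^2+\cE(u,t)\le C\nu(1+\alpha)t;
\end{equation}
see \cite{WWX} and \cite{P}, and \cite{Dem} for rough planar data. This
says nothing about no-slip conditions. There, by Kato's theorem
\cite{Kato}, convergence is equivalent to $\cE\to0$, and the
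unconditional bounds of Vasseur and Yang \cite{VY} do not tend to zero
with $\nu$.

Prandtl's theory predicts a layer of width $\nu^{1/2}$ for every
$\alpha$, and hence
\begin{equation}\label{e:Prandtl}
 \norm{u(t)-\ol u(t)}_{L^2}^2+\cE(u,t)\le C\nu^{1/2}.
\end{equation}
The theory has been justified for analytic data \cite{SC}, for vorticity
supported away from the wall \cite{Mae}, and for circularly symmetric
planar flows \cite{LMNT}. In the other direction, Grenier \cite{G} and
Grenier and Nguyen \cite{GN} show that perturbations of the data and
force of size $\nu^N$ can destroy Prandtl's expansion, in the latter
case by an amount of order one in $L^\infty$. Paddick \cite{P} treats
Navier conditions. These instabilities take place on the scale
$\nu^{1/2}$ or below and are compatible with \eqref{e:Prandtl}. We know
of no earlier example, with a fixed smooth boundary and a smooth Euler
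solution, in which \eqref{e:Prandtl} has been shown to fail.

We give such an example. Let $u^0=r\e_\theta$ and $\alpha=\nu^{-\beta}$
with $1/2<\beta\le\infty$. In Theorem~\ref{T:Fixed} we find a single
force $f$, as small as we like in $C^\infty(\ol\Omega\times[0,1])$, and
a sequence of viscosities along which every Leray-Hopf solution
satisfies
\begin{equation}\label{e:Main}
 \sup_{t\le1}\norm{u(t)-\ol u(t)}_{L^2}^2\ge\nu^{\sigma_*+o(1)},\qquad
 \cE(u,1)\ge\nu^{\sigma_*+o(1)},
\end{equation}
where $\sigma_*=\max\{1-\beta,1/3\}$. Thus \eqref{e:Prandtl} fails for
no-slip conditions. It holds for Navier conditions and all smooth data
exactly when $\beta\le1/2$, and the exponent in \eqref{e:Upper} is
optimal for $1/2<\beta\le2/3$. When $f=0$, the same initial velocity
gives a circularly symmetric planar flow, which obeys
\eqref{e:Prandtl}.

Behind \eqref{e:Main} is Theorem~\ref{T:Thick}: for each $\sigma$ in
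$(1/3,1/2)$, a force smaller than any given power of $\nu$ produces a
layer of width $\nu^\sigma t$, with wall friction at least of order
$\nu^\sigma$, that persists up to $t=1$.

In the introduction to \cite{K2006} it is suggested that no rate of
convergence is to be expected when the vorticity is only in $L^p$.
Theorem~\ref{T:Rough} is a three-dimensional result in that direction.
For an explicit H\"older continuous steady Euler flow and a fixed smooth
force, the dissipation is at least $\nu^{o(1)}$ along a sequence, for
any choice of $\alpha$.

We do not decide whether the no-slip vanishing viscosity limit itself
can fail, since our lower bounds tend to zero. Nor can we dispense with
the force or with the third dimension.

The proofs rest on Theorem~\ref{T:Realize}. It says that a centrifugally
unstable swirling flow can be made to evolve under a prescribed Reynolds
stress at the cost of a force of size $\nu^N$. The stress is carried by
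short helical waves. Each wave grows from a negligible seed, transports
angular momentum, and is then sheared until viscosity removes it. The
exponent $1/3$ arises as follows. A viscous sublayer of width $d$
transmits a stress $\nu/d$. At its edge the waves grow at the rate
$d^{-1/2}$ and are damped at a rate of at least $\nu/d^2$, so we need
$d\gg\nu^{2/3}$.

This balance is Malkus's marginal stability argument \cite{Mal}. That
short G\"ortler vortices can reshape a boundary layer was found by
formal asymptotics by Hall and Lakin \cite{HL}, and the linear theory of
such waves goes back to \cite{LS} and \cite{LH}. We take from convex
integration \cite{DS} the idea of matching a prescribed stress with
oscillations, and from \cite{G} and \cite{CM} that of letting an
instability amplify what a very small force supplies. To the best of our
recollection, shear-amplified pulses also serve to supply a stress in
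OpenAI's 2026 work on blowup for the forced Navier-Stokes equations. We
have not been able to consult that work and use no result from it.

We write $A\lesssim B$ when $A\le CB$ for all small $\nu$, with $C$
independent of $\nu$, of $\alpha$, and of any index labeling a region of
space-time. We write $A\approx B$ when $A\lesssim B\lesssim A$. A set in
the $(r,t)$-plane is identified with the corresponding subset of
$\Omega\times\R$.

\section{Weak Solutions}\label{S:Weak}

\noindent By a Leray-Hopf solution we mean a weak solution to
\eqref{e:NS}, \eqref{e:BC} in $C_w([0,1];L^2)\cap L^2([0,1];H^1)$ for
which
\[
 \tfrac12\norm{u(t)}_{L^2}^2+\cE(u,t)
 +\nu\alpha\int_0^t\norm u_{L^2(\Gamma)}^2
 \le\tfrac12\norm{u^0}_{L^2}^2+\int_0^t(f,u)
\]
for all $t$. If $\alpha=\infty$ the trace of $u$ vanishes and the
boundary term is omitted. Such solutions exist, and bounded ones satisfy
the energy equality. Subtracting from this inequality the weak
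formulation tested with a smooth $\ol u$ leaves the viscous terms
$2\nu\int D(u):D(\ol u)$ and $\nu\alpha\int_\Gamma u\cdot\ol u$, and
Young's and Gronwall's inequalities then give \eqref{e:Upper}.

We will need weak-strong stability at a fixed viscosity.

\begin{lemma}\label{L:Stable}
Let $u$ and $\tilde u$ be Leray-Hopf solutions with the same $\nu$,
$\alpha$, and $u^0$, and with forces $f$ and $\tilde f$. If $u$ is
bounded, then for $t\le1$,
\[
 \norm{(\tilde u-u)(t)}_{L^2}^2+\cE(\tilde u-u,t)
 \le C(\nu,\norm u_{L^\infty})
 \norm{\tilde f-f}_{L^\infty(\Omega\times[0,t])}^2.
\]
\end{lemma}

\begin{proof}
This is Serrin's argument \cite{S}. The difference $w=\tilde u-u$
satisfies the energy inequality with force $\tilde f-f$ and the
additional term $\iint(w\cdot\nabla w)\cdot u$. Korn's inequality,
$\norm{\nabla w}_{L^2}\le C(\norm{D(w)}_{L^2}+\norm w_{L^2})$, allows us
to absorb this term, and Gronwall's inequality applies.
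\end{proof}

\section{Mean Flows}\label{S:Mean}

\noindent Let $\cD=r^{-3}\prt_r r^3\prt_r$, the radial Laplacian in
$\R^4$. A swirling flow $r\Theta(r,t)\e_\theta$ subject to a Reynolds
stress $F(r,t)$, the average of $u_ru_\theta$, satisfies
\begin{equation}\label{e:Mean}
 \prt_t\Theta=\nu\cD\Theta-r^{-3}\prt_r(r^2F),\qquad
 \prt_r\Theta+\alpha\Theta=0\text{ at }r=1,
\end{equation}
where the boundary condition means $\Theta=0$ if $\alpha=\infty$.

We call a family of smooth functions $g\ge0$ \emph{flat} if
$\abs{\prt^jg}\le C(j,\eta)g^{1-\eta}$ for every multi-index $j$ and
every $\eta$ in $(0,1)$. The usual bump function $e^{-1/(1-x^2)}$ is
flat. Flatness is preserved by products, by composition with maps having
bounded derivatives, and by multiplication by functions that are
$\approx1$ and have bounded derivatives. In particular, $\R$ has a
partition of unity by translates of one flat function.

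\begin{definition}\label{D:Admissible}
Fix $\eps>0$ and let $\delta=\nu^\eps$. Suppose that, for each small
$\nu$, $\Theta$ is smooth for $0<t\le2$, is bounded uniformly in $\nu$,
and solves \eqref{e:Mean} for $t\le1$ with initial value $\Theta^0$.
Suppose that $F$ is a finite sum $\sum_iF_i$. We say that $(\Theta,F)$
is \emph{admissible} if there are numbers $\gamma_i>0$ and boxes
\[
 B_i=\{\abs{r-r_i}\le2L_i,\ \abs{t-t_i}\le2T_i\}
 \subset\{\tfrac12<r<1,\ 0<t<2\}
\]
with the following properties.
\begin{enumerate}
\item[(i)] $L_i\ge\nu$, $\ \nu T_i\lesssim L_i^2$, and
 $\gamma_iT_i\gtrsim\delta^{-2}$.
\item[(ii)] On $B_i$ we have $\Theta\approx1$,
 $-\prt_r\Theta\approx\gamma_i^2$, and
 \[
  \abs{(L_i\prt_r)^j(T_i\prt_t)^l\Theta}\le C(j,l)\gamma_i^2L_i
  \quad\text{for }j+l\ge1.
 \]
\item[(iii)] $F_i=\gamma_i^2L_i^2T_i^{-1}
 g_i\big(\frac{r-r_i}{L_i},\frac{t-t_i}{T_i}\big)$, where the $g_i$ form
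 a flat family supported in $[-1,1]^2$.
\item[(iv)] Each $B_i$ meets a bounded number of boxes $B_j$, and for
 these $L_j\approx L_i$ and $\gamma_j\approx\gamma_i$.
\end{enumerate}
\end{definition}

By Rayleigh's criterion, $\gamma_i$ is the local growth rate of the
centrifugal instability. Condition (i) makes this rate much greater than
the rate at which the mean flow changes. From (i) and (ii),
\begin{equation}\label{e:Scales}
 \gamma_i^2L_i\lesssim1,\qquad \gamma_i\lesssim\nu^{-1/2},\qquad
 \frac1{\gamma_i}+\frac{\nu}{\gamma_iL_i^2}\lesssim\delta^2.
\end{equation}

\begin{theorem}\label{T:Realize}
Let $(\Theta,F)$ be admissible and let $N$ be a positive integer. For
all small $\nu$ there is a solution $u$ to \eqref{e:NS}, \eqref{e:BC} on
$[0,1]$, with $u^0=r\Theta^0\e_\theta$, such that $f$ and
$u-r\Theta\e_\theta$ are smooth and supported in $\bigcup_iB_i$, and
\[
 \norm f_{C^N(\ol\Omega\times[0,1])}\le\nu^N,\qquad
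 \norm{u-r\Theta\e_\theta}_{L^\infty}\le\delta^{1/2}.
\]
\end{theorem}

Near $t=0$ this solution is given by a linear heat equation, so it is a
bounded Leray-Hopf solution. We prove the theorem in the next two
sections.

\section{A Pair of Waves}\label{S:Waves}

\noindent Fix a large $N$, with $\nu^N\le\delta$. We call a family of
fields \emph{negligible} if, for every $l$, its $C^l$-norm in space and
time is $\lesssim\nu^{N-C(l)}$, where $C(l)$ does not depend on $N$.
Since $N$ is arbitrary, it suffices to prove Theorem~\ref{T:Realize}
with a negligible force. Let
\[
 \cN(u,p)=\prt_tu+u\cdot\nabla u+\nabla p-\nu\Delta u.
\]
The $(\theta,z)$-average of the radial component of $\cN$ is the
gradient of a function of $(r,t)$. We absorb it into the pressure and
disregard it from now on.

In this section we work in one \emph{cell},
\[
 x=\frac{r-r_0}L\in[-2,2],\qquad s=\gamma(t-t_0)\in[0,2\Lambda],\qquad
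 \Lambda\approx\log^2(1/\nu),
\]
on which $1/2<r<1$. We assume that $L\ge\nu$ and that $L$ and $\gamma$
satisfy \eqref{e:Scales}.

Let $\cO$ be the class of families of smooth functions of $x$, $s$, and
an angle $\phi$, each of whose derivatives (of order zero or more) is
$\lesssim\nu^{-\eta}$ for every $\eta>0$. It is an algebra that contains
$\Lambda$ and is stable under differentiation and under integration in
$s$. If $w>0$ and $\log w\in\cO$, then $w\cO$ is stable under
differentiation. We write $\langle\cdot\rangle$ for the average in
$\phi$ and $\prt_\phi^{-1}$ for the antiderivative with average zero.

\begin{lemma}\label{L:Cell}
Let $\Theta(r,t)$ be given on the cell, and put
$S=-\gamma^{-2}r\prt_r\Theta$. Assume that $\Theta\approx1$, that
$S\approx1$, and that all derivatives of both in $(x,s)$ are bounded.
Let $F=\gamma^3L^2g$, where $g\ge0$ is supported in $\abs x\le1$,
$\Lambda/2\le s\le3\Lambda/2$. Put
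\[
 a(x)=\Big(\int_0^{2\Lambda}g\,ds+\nu^{2N}\Big)^{1/2},
\]
and assume that $a\in\delta\cO$, $\log a\in\cO$, and $g\in a^2\cO$.

Then there are smooth $u'$ and $p'$, supported in the cell, with
$\dv u'=0$ and $\abs{u'}\lesssim\delta^{3/4}$, such that
\[
 \cN(r\Theta\e_\theta+u',p')-\cN(r\Theta\e_\theta,0)
 -r^{-2}\prt_r(r^2F)\e_\theta
\]
is negligible.
\end{lemma}

\begin{proof}
We use one wave on $J_+=[0,\Lambda]$ and one of the opposite handedness
on $J_-=[\Lambda,2\Lambda]$. A sign $\pm$ always refers to $J_\pm$, and
$s_\pm$ is the left endpoint of $J_\pm$. Quantities belonging to the
waves are defined on each interval separately. Let $\chi(s)$ be a cutoff
that vanishes within distance $1$ of $\{0,\Lambda,2\Lambda\}$ and equals
$1$ beyond distance $2$.

\smallskip
\emph{Step 1: The form of the solution.} For constants $\lambda_0$ and
$K_0$ to be chosen in Step 3, let
\begin{gather*}
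 k=\lceil(\lambda_0\gamma/\nu)^{1/2}\rceil,\qquad
 m=\pm\lceil K_0k/(\gamma\Lambda)\rceil,\\
 \lambda=\frac{\nu k^2}\gamma,\qquad \kappa=\frac1{kL},\qquad
 \mu=\frac{\gamma m}{kr}.
\end{gather*}
By \eqref{e:Scales}, $k/\gamma\gtrsim\nu^{-1/4}$. Hence
$\lambda\to\lambda_0$, $\abs\mu=(1+o(1))K_0/(r\Lambda)$, and
$\kappa\lesssim\delta$. We look for the total velocity and the pressure
in the form
\begin{equation}\label{e:Ansatz}
 \begin{split}
 u&=r\widehat\Theta\e_\theta+W\e_z
   +\gamma L(v_1\e_r+\gamma v_2\e_\theta+v_3\e_z),\qquad
   p'=\gamma^2Lk^{-1}\varpi,\\
 \widehat\Theta&=\Theta-\gamma^2Lr^{-3}\prt_x(r^2M_1),\qquad
 W=-\gamma Lr^{-1}\prt_x(rM_2).
 \end{split}
\end{equation}
Here $M=(M_1,M_2)$ depends on $(x,s)$. The $v_j$ and $\varpi$ depend on
$(x,s,\phi)$, have average zero in $\phi$, and are evaluated at
\[
 \phi=kz+m\theta+\psi(r,t),\qquad
 \prt_t\psi=-m\widehat\Theta-kW,\qquad
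 \psi|_{s=s_\pm}=\pm k(r-r_0).
\]
The phase is thus transported by the corrected mean flow. Define
\[
 \cL M=\Big(r\prt_x\big(r^{-3}\prt_x(r^2M_1)\big),\
            \prt_x\big(r^{-1}\prt_x(rM_2)\big)\Big).
\]
Then $\xi=k^{-1}\prt_r\psi$ is given by
\begin{equation}\label{e:Xi}
 \xi=\xi_0+\int_{s_\pm}^s\big(\mu(\cL M)_1+(\cL M)_2\big),\qquad
 \xi_0=\pm1+\int_{s_\pm}^s\mu S.
\end{equation}
The condition $\dv u=0$ is equivalent to
\begin{equation}\label{e:v3}
 v_3=-\xi v_1-\mu v_2-\kappa r^{-1}\prt_x(r\prt_\phi^{-1}v_1).
\end{equation}
We take this as the definition of $v_3$, and write $v=(v_1,v_2)$.

\smallskip
\emph{Step 2: The equations.} The $(\theta,z)$-average of the expression
in the statement of the lemma vanishes if
\begin{equation}\label{e:M}
 \prt_sM=\Phi(v,M)-(g,0)+\lambda\kappa^2\cL M,\qquad
 \Phi=\big(\langle v_1v_2\rangle,\langle v_1v_3\rangle\big).
\end{equation}
To write down its oscillating part, let $X=\kappa\prt_x+\xi\prt_\phi$
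and
\begin{align*}
 \cT={}&\prt_s+v_1\prt_x
   -r^{-1}\big[\prt_x(r\prt_\phi^{-1}v_1)\big]\prt_\phi\\
  &-\lambda\big(X^2+\kappa Lr^{-1}X
   +(1+\gamma^{-2}\mu^2)\prt_\phi^2\big).
\end{align*}
The third term is $\kappa^{-1}(\xi v_1+\mu v_2+v_3)\prt_\phi$, rewritten
using \eqref{e:v3}; no negative power of $\kappa$ remains. By the
Navier-Stokes equations in cylindrical coordinates, the oscillating part
vanishes if the following hold modulo functions independent of $\phi$:
\begin{equation}\label{e:Osc}
 \begin{split}
 &\cT v_1-2\widehat\Theta v_2-\frac{\gamma^2L}rv_2^2+X\varpi
   +\frac\nu{\gamma r^2}(v_1+2m\gamma\prt_\phi v_2)=0,\\
 &\cT v_2-\Big(S+(\cL M)_1-\frac{2\widehat\Theta}{\gamma^2}\Big)v_1
   +\frac Lrv_1v_2+\frac\mu{\gamma^2}\prt_\phi\varpi\\
 &\hspace{12em}
   +\frac\nu{\gamma r^2}\Big(v_2-\frac{2m}\gamma\prt_\phi v_1\Big)=0,\\
 &\cT v_3-(\cL M)_2v_1+\prt_\phi\varpi=0.
 \end{split}
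\end{equation}

By a \emph{remainder} we mean a finite sum of multilinear expressions in
$v$ and $M$ with coefficients in $\cO$. They may involve derivatives,
$\prt_\phi^{-1}$, removal of the average, and integrals in $s$ of terms
linear in $M$. Each must contain a factor $v$ and, in addition, a factor
$\delta$, a factor $M$, or a second factor $v$.

Let $D_0=\prt_s-\lambda(1+\xi_0^2)\prt_\phi^2$. Each of $\kappa$,
$\gamma^{-1}$, and $\nu m=\lambda\mu r\kappa L$ lies in $\delta\cO$, and
$\gamma^2L\lesssim1$. We define $\varpi$ by the last equation in
\eqref{e:Osc}. Up to remainders, \eqref{e:Osc} then reads
\[
 D_0v_1+\xi_0\prt_\phi\varpi=2\Theta v_2,\qquad D_0v_2=Sv_1,\qquad
 \prt_\phi\varpi=D_0(\xi_0v_1+\mu v_2).
\]
Because $\prt_s\xi_0=\mu S$, the last two equations give
$\prt_\phi\varpi=\xi_0D_0v_1+2(\prt_s\xi_0)v_1$. So with
$q=(1+\xi_0^2)v_1$, the system \eqref{e:Osc} is equivalent to
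\begin{equation}\label{e:Reduced}
 D_0q-2\Theta v_2=\cR_1(v,M),\qquad
 D_0v_2-\frac S{1+\xi_0^2}\,q=\cR_2(v,M),
\end{equation}
where $\cR=(\cR_1,\cR_2)$ is a remainder with average zero. The passage
between the two systems is by a triangular matrix with unit diagonal and
entries in $\cO$, so it preserves the size of errors.

\smallskip
\emph{Step 3: The leading wave.} The pair $(q,v_2)=E\,(1,R)\cos\phi$
solves \eqref{e:Reduced} with $\cR=0$ if
\[
 \prt_sR=\frac S{1+\xi_0^2}-2\Theta R^2,\qquad
 \prt_s\log E=2\Theta R-\lambda(1+\xi_0^2).
\]
Take $R=1$ at $s=s_\pm$. With constants independent of $\lambda_0$ and
$K_0$, we have $\abs{\xi_0}-1\approx K_0(s-s_\pm)/\Lambda$ and
$0<R\le C$, and we have $R\ge c$ as long as $\abs{\xi_0}\le2$. Fix
$\lambda_0$ so small that $\prt_s\log E\ge c'>0$ while
$\abs{\xi_0}\le2$. Then fix $K_0$ so large that $\prt_s\log E\le-1$ on
the second half of $J_\pm$.

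With these choices $\xi_0$ and its derivatives are bounded, and
$R\approx1$. Each $x$-derivative of $R$ solves a linear equation with
the damping coefficient $4\Theta R\approx1$. By induction, all
derivatives of $R$ are bounded.

For amplitudes $A=(A_+(x),A_-(x))$, let
\[
 v^A=A_\pm E\Big(\frac1{1+\xi_0^2},R\Big)\cos\phi,\qquad
 P=\frac{E^2R}{2(1+\xi_0^2)}
   \Big(1,-\frac{\xi_0}{(1+\xi_0^2)R}-\mu\Big).
\]
Then $A_\pm^2P$ is the value of $\Phi(v^A,M)$ when $M$ and $\kappa$ are
set to zero. For each $x$ we choose the initial value of $E>0$ so that
the first component of
\begin{equation}\label{e:Norm}
 \int_{J_\pm}\chi^2P\,ds=(1,\mp h_\pm)
\end{equation}
is indeed $1$. Since $\xi_0$ and $\mu$ both have the sign $\pm$, the
functions $h_\pm(x)$ defined by \eqref{e:Norm} satisfy $h_\pm\approx1$.
Also $\log E$ and $h_\pm$ lie in $\cO$.

Because $\prt_s\log E$ is bounded, \eqref{e:Norm} gives $E\lesssim1$.
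Moreover $E$ first grows and finally decays exponentially, each time
over an interval of length $\approx\Lambda$. Therefore
\begin{equation}\label{e:Ends}
 E\le e^{-c\Lambda}\le\nu^N\quad\text{wherever }\chi\ne1.
\end{equation}

\smallskip
\emph{Step 4: The linear problem.} Let $\cG$ map a right-hand side of
\eqref{e:Reduced} with average zero to the solution $v$ that vanishes at
$s=s_\pm$. We claim that
\begin{equation}\label{e:G}
 \cG\colon aE\cO\to aE\cO.
\end{equation}
The Fourier coefficient of $(q,v_2)$ of order $n\ne0$ solves a system of
two ordinary differential equations with matrix
\[
 \begin{pmatrix}-\lambda n^2(1+\xi_0^2)&2\Theta\\
  S/(1+\xi_0^2)&-\lambda n^2(1+\xi_0^2)\end{pmatrix}.
\]
The off-diagonal entries are positive, and $E\,(1,R)$ is a supersolution
with comparable components. So the propagator from $s'$ to $s\ge s'$ has
norm $\lesssim E(s)/E(s')$, uniformly in $n$. Duhamel's formula now
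bounds the solution, with the loss of a factor $\Lambda$. Each
derivative in $x$ or $s$ costs in addition at most a factor
$Cn^2\Lambda$. The Fourier coefficients of the right-hand side decay
faster than any power of $n$, and \eqref{e:G} follows.

\smallskip
\emph{Step 5: Iteration.} We write $v=v^A+w$, and use $A$ to bring $M$
back to nearly zero at $s=2\Lambda$. Given $(w,A,M)$, define
$(w',A',M')$ by the successive formulas
\begin{equation}\label{e:Iterate}
 \begin{split}
 &w'=\cG\cR(v^A+w,M),\\
 &H=\chi^2\big(\Phi(v^A+w',M)-A_\pm^2P\big)+\lambda\kappa^2\cL M,\\
 &(A_+')^2(1,-h_+)+(A_-')^2(1,h_-)=(a^2,0)-\int_0^{2\Lambda}H\,ds,\\
 &M'=\int_0^s\big(\chi^2(A_\pm')^2P+H-(g,0)\big).
 \end{split}
\end{equation}
Suppose that
\begin{equation}\label{e:Class}
 (w,A,M)\in aE\cO\times a\cO\times a^2\cO.
\end{equation}
Since $aE$ and $a^2$ lie in $\delta\cO$, every remainder lies in
$\delta aE\cO$. By \eqref{e:G}, so does $w'$. Each term of $H$ is at
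least quadratic in $a$ and contains in addition a factor $\delta$ coming
from $w'$, $\kappa$, or $M$. Thus $H\in\delta a^2\cO$, and
\[
 \frac{(A_\pm')^2}{a^2}\in\frac{h_\mp}{h_++h_-}+\delta\cO.
\]
For small $\nu$ we can take positive square roots, and
$A_\pm'\approx a$. Hence $(w',A',M')$ again satisfies \eqref{e:Class}.
The factor $\chi^2$ keeps $M'$ smooth across $s=\Lambda$. By
\eqref{e:Norm}, $M'(2\Lambda)=(\nu^{2N},0)$.

Next suppose that two triples satisfy \eqref{e:Class} and differ by
$\delta^j$ times an element of the same class. By multilinearity, the
corresponding values of $w'$ differ by an element of $\delta^{j+1}aE\cO$.
Those of $H$ then differ by an element of $\delta^{j+1}a^2\cO$. As
$A'_\pm\approx a$, the new triples differ by $\delta^{j+1}$ times an
element of the class.

Starting from $(0,0,0)$, we iterate a fixed number $n$ of times, where
$\delta^{n-2}\le\nu^N$. The last two iterates differ by elements of
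$\nu^N\cO$. In view of \eqref{e:Ends}, the last iterate therefore solves
\eqref{e:M} and \eqref{e:Reduced} with errors in $\nu^N\cO$.

\smallskip
\emph{Step 6: Cutoffs.} Every iterate of $M$ vanishes for $s\le1$. For
$s\ge2\Lambda-1$,
\[
 M'=(\nu^{2N},0)-\lambda\kappa^2\int_s^{2\Lambda}\cL M,
\]
so by induction the last iterate lies in $\nu^N\cO$ there. For
$\abs x\ge1$ we have $a=\nu^N$.

Multiply $v_1$, $v_2$, and $\varpi$ by $\chi$, and cut off $M$ in the
interval $2\Lambda-1<s<2\Lambda$. Cut off all of them in $1<\abs x<2$.
Keep the same phase and the same $\xi$, and define $v_3$ again by
\eqref{e:v3}, so that the divergence remains zero. These changes lie in
$\nu^N\cO$.

Finally, $1/L$, $\gamma$, $k$, $m$, and each derivative of $\psi$ are
bounded by powers of $1/\nu$ that do not depend on $N$. All the errors
are therefore negligible in the original variables. The bound on
$u'=u-r\Theta\e_\theta$ follows from \eqref{e:Ansatz}, from
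$\gamma^2L\lesssim1$, and from $a\in\delta\cO$.
\end{proof}

\section{Realization of a Mean Flow}\label{S:Realize}

\noindent Waves with different phases would interact strongly if they
overlapped. We therefore concentrate the stress on disjoint cells before
applying Lemma~\ref{L:Cell}.

\begin{proof}[Proof of Theorem~\ref{T:Realize}]
Let $\ell=\log^2(1/\nu)$, and let $P_i$ be the integer power of $2$ in
$[\ell/\gamma_i,2\ell/\gamma_i)$. Then $P_i/T_i\lesssim\ell\delta^2$.

For each $i$ in turn we choose a $P_i$-periodic family of time intervals
of length $c_1P_i$, the \emph{slots} of $B_i$. We require them to be
disjoint from the slots already chosen for boxes that meet $B_i$. By
(iv), those slots project to a bounded number of arcs in $\R/P_i\Z$,
each of length $\lesssim c_1P_i$. So the choice is possible if the
constant $c_1$ is small.

Let $b_i(t)\ge0$ be $P_i$-periodic with average $1$, and equal on each
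slot to a rescaled copy of a fixed bump function supported in the middle
half of the slot. It vanishes off the slots. Let $b_i^{(0)}=b_i-1$, and
let $b_i^{(j)}$ be the antiderivative of $b_i^{(j-1)}$ with average
zero, so that $\abs{b_i^{(j)}}\lesssim P_i^j$. Put
\[
 G_i=-r^{-3}\prt_r(r^2F_i),\qquad
 \Theta_i=\sum_{j=1}^nb_i^{(j)}(\nu\cD-\prt_t)^{j-1}G_i.
\]
The sum telescopes when we apply the heat operator:
\[
 (\prt_t-\nu\cD)\Theta_i=(b_i-1)G_i-b_i^{(n)}(\nu\cD-\prt_t)^nG_i.
\]
By (i) and (iii), each application of $\nu\cD-\prt_t$ costs a factor
$C/T_i$. The last term is thus negligible for large $n$. Also,
$\Theta_i$ and its derivatives with respect to $L_i\prt_r$ and
$\gamma_i^{-1}\prt_t$ are $\lesssim\ell\delta^2\gamma_i^2L_i$. With
$\Theta^\sharp=\Theta+\sum_i\Theta_i$, it follows that
\begin{equation}\label{e:Sharp}
 \cN(r\Theta^\sharp\e_\theta,0)
 +\sum_ir^{-2}\prt_r(r^2b_iF_i)\e_\theta
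\end{equation}
is negligible for $t\le1$ and is supported in the boxes.

For each slot $I$ of $B_i$ on which $b_iF_i$ is not identically zero,
form the cell $\{\abs{r-r_i}\le2L_i\}\times I$. It lies in $B_i$, and
these cells are pairwise disjoint. On each of them $\Theta^\sharp$
satisfies the hypotheses of Lemma~\ref{L:Cell}, with $L=L_i$,
$\gamma=\gamma_i$, and $2\Lambda=c_1\gamma_iP_i$.

It remains to check the hypotheses on
$g=(\gamma_iT_i)^{-1}b_ig_i$. Let
$\tilde g=(\gamma_iT_i)^{-1}g_i+\nu^{2N}$. By flatness, each derivative
of $\tilde g$ in $x$ and $t/T_i$ is at most
$C\tilde g^{1-\eta}\le C\nu^{-2N\eta}\tilde g$, for every $\eta>0$.
Across a slot, $t/T_i$ changes by $O(\ell\delta^2)$, so $\tilde g$
changes by at most a factor of $2$. Consequently
\[
 \Lambda\tilde g\lesssim\int b_i\tilde g\,ds\lesssim\Lambda a^2.
\]
This gives $g\in a^2\cO$ and $\log a\in\cO$. Finally,
$a^2\lesssim\Lambda\delta^2$, so $a\in\delta\cO$.

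Add to $r\Theta^\sharp\e_\theta$ the fields $u'$ that
Lemma~\ref{L:Cell} gives on all the cells. Their supports are disjoint,
so by \eqref{e:Sharp} the sum solves \eqref{e:NS} with a negligible
force. It coincides with $r\Theta\e_\theta$ near $\Gamma$ and near
$t=0$, and differs from it everywhere by $O(\delta^{3/4})$.
\end{proof}

\section{A Thick Boundary Layer}\label{S:Layer}

\noindent Fix $\sigma$ in $(1/3,1/2)$, let $d=\nu^{1-\sigma}$, and
assume that $\alpha d\ge1$. We construct an admissible mean flow having
a viscous sublayer of width $d$ and a front that leaves the wall at the
speed $\nu/d=\nu^\sigma$. Let
\[
 Y=\frac{1-r^4}{4d},\qquad \tau=\frac{\nu t}{d^2},\qquad
 \rho=\frac{Y(\tau-Y)}\tau.
\]
The front is $Y=\tau$, and behind it $\rho\approx\min\{Y,\tau-Y\}$. Let
$\zeta(\rho)=\rho^{4/3}e^{-1/(\rho-1)}$ for $\rho>1$, and
$\zeta(\rho)=0$ otherwise. We use $\nu\zeta(\rho)$ as an eddy viscosity.
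That is, we let $\Theta$ solve \eqref{e:Mean} for $t\le2$ with
\begin{equation}\label{e:Eddy}
 F=-\nu\zeta(\rho)\,r\prt_r\Theta,\qquad\Theta^0=1.
\end{equation}
This is a linear parabolic problem. For $w=1-\Theta$ it reads
\begin{equation}\label{e:w}
 w_\tau=(Kw_Y)_Y,\qquad K=r^6(1+\zeta(\rho)),
\end{equation}
with $w=0$ initially and $-w_Y=\alpha d(1-w)$ at $Y=0$. (If
$\alpha=\infty$ then $w=1$ there.) Note that $r=1-o(1)$ wherever
$Y\le\tau+C$. Let $Q=-Kw_Y$ be the total flux.

\begin{lemma}\label{L:Flux}
We have $0\le w\le\min\{1,e^{-(Y-\tau)/2}\}$. For $\tau\ge2$ and
$0\le Y\le\tau$ we have $w\gtrsim1$ and $Q\gtrsim1$. If in addition
$Y\ge1/2$, then $Q\lesssim1$.
\end{lemma}

\begin{proof}
The maximum principle gives $0\le w\le1$. For $Y\ge\tau$ we have
$K\le1$ and $\abs{K_Y}\le6d$, so $e^{-(Y-\tau)/2}$ is a supersolution
there. This proves the first assertion.

For the lower bound on $w$, let $Z=\int_0^YK^{-1}\,dY'$ and
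$\tau\ge1$. Since $4/3>1$, there is a constant $Z_0$ such that
$Z\le Z_0$ for $Y\le\tau$. Since $\rho_\tau=(Y/\tau)^2$,
\[
 -Z_\tau\lesssim\int_0^{\min\{Y,\tau\}}
   \Big(\frac{Y'}\tau\Big)^2(1+\rho)^{-7/3}\,dY'.
\]
For $Y\le\tau/2$ this is
$\lesssim\tau^{-2}(1+Y)^{2/3}\lesssim(1+Y)^{-4/3}$. For $Y\ge\tau/2$ it
is $\lesssim(1+(\tau-Y)_+)^{-4/3}$. In both cases $-Z_\tau\le C_1/K$,
which says that $e^{-C_1Z}$ is a subsolution of \eqref{e:w}. So is
\[
 w_-=c\,\big(e^{-C_1Z}-\tfrac12e^{-C_1Z_0}\big)_+,
\]
which is supported in $Y\le\tau+C$. Because $\alpha d\ge1$, it satisfies
the boundary inequality at $Y=0$ if $c$ is small.

At $\tau=1$, $w$ is bounded below on bounded intervals of $Y$. Indeed,
it is smallest when $\alpha d=1$, and in that case it converges as
$\nu\to0$ to a positive solution of the heat equation on the half-line.
Thus $w\ge w_-$ for $\tau\ge1$ if $c$ is small, and so $w\gtrsim1$ for
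$\tau\ge1$ and $Y\le\tau$.

The flux satisfies
\begin{equation}\label{e:Q}
 Q_\tau=KQ_{YY}+\frac{K_\tau}KQ,\qquad
 0\le\frac{K_\tau}K\lesssim\frac1{1+\rho_+}.
\end{equation}
For $\tau\le4$ we have $\zeta=0$, so $w$ increases in time by comparison
with its time translates. Then $Q_Y=-w_\tau\le0$, and $Q\ge0$ because
$Q$ vanishes on the axis. Since $Q\ge0$ at $Y=0$, the maximum principle
keeps $Q\ge0$ afterward.

Let $\tau\ge2$. At time $\tau-1$, our bounds show that $w$ drops by an
amount $\gtrsim1$ between $Y=\tau-1$ and $Y=\tau+C$. So $Q\gtrsim1$ at
some point of that interval. Within a bounded distance of the front,
\eqref{e:Q} is uniformly parabolic with bounded smooth coefficients.
Harnack's inequality therefore gives $Q(\tau,\tau)\gtrsim1$. By
monotonicity, $Q\gtrsim1$ also on the segment $\tau=2$, $0\le Y\le2$.

In the region $0<Y<\tau$, $\tau>2$, we have $Q_\tau\ge KQ_{YY}$. At
$Y=0$ we have $Q_\tau=\alpha d\,Q_Y$, or $Q_Y=0$ if $\alpha=\infty$. By
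Hopf's lemma no new minimum can occur there. Hence $Q\gtrsim1$
throughout the region.

For the upper bound, fix a large constant $\rho_1$. Where
$\rho\le\rho_1$, $1/2\le Y\le\tau$, and $\tau\ge2$, the interior
gradient estimate for \eqref{e:w} gives $Q\lesssim1$. Where
$\rho>\rho_1$ we use the barrier $Q_+=2-\rho^{-1/6}$, which increases
with $\tau$. The identities $\rho_{YY}=-2/\tau$ and
$\rho_Y^2+4\rho/\tau=1$ give
\[
 -K\prt_Y^2Q_+\gtrsim\rho^{4/3}\rho^{-13/6}=\rho^{-5/6}.
\]
This exceeds $(K_\tau/K)Q_+$ if $\rho_1$ is large. So $Q_+$ is a
supersolution of \eqref{e:Q} there, and $Q\lesssim Q_+$.
\end{proof}

\begin{lemma}\label{L:Admissible}
The mean flow defined by \eqref{e:Eddy} is admissible, with
$\delta=\nu^{(3\sigma-1)/4}$.
\end{lemma}

\begin{proof}
Decompose $F$ by a flat partition of unity in $\log_2\rho$ into pieces
supported where $\rho_0/2\le\rho\le2\rho_0$, with $\rho_0=1,2,4,\dots$.
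For each $\rho_0$ set
\[
 L=c_0d\rho_0,\qquad T=c_0\nu^{-1}d^2\rho_0^{2/3},\qquad
 \gamma^2=d^{-1}\rho_0^{-4/3},
\]
where $c_0=10^{-3}$. Decompose further by flat partitions of unity in
$r/L$ and $t/T$. Let the $F_i$ be those pieces that do not vanish
identically for $t\le1$.

Behind the front, $\rho$ is $1$-Lipschitz in each of $Y$ and $\tau$. So
on each box $B_i$, and on its double, we have $\rho\approx\rho_0$ and
$\rho>1/2$. In particular $1/2<Y<\tau$ and $\tau>2$ there. This locates
the boxes as required and proves (iv). Property (i) holds because
$\gamma T=c_0d^{3/2}/\nu=c_0\delta^{-2}$.

By Lemma~\ref{L:Flux}, $Q\approx1$ on the doubled boxes. Hence
\[
 -\prt_r\Theta=\frac{r^3Q}{dK}\approx\gamma^2,\qquad
 \Theta\ge\int_0^{1/2}\frac QK\,dY\gtrsim1.
\]
In the variables $Y/\rho_0$ and $\tau/\rho_0^{2/3}$, equation
\eqref{e:Q} is uniformly parabolic, and its coefficients have bounded
derivatives of every order. Interior estimates bound all derivatives of
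$Q$ in these variables. Since $\Theta_Y=Q/K$ and $\Theta_\tau=Q_Y$, this
proves (ii). Finally, $\nu\rho_0^{4/3}\approx L^2/T$, and
$\rho_0^{-4/3}\zeta(\rho)$ is flat in the rescaled variables. This
proves (iii).
\end{proof}

\section{Vanishing Viscosity}\label{S:VV}

\noindent The rigid rotation $r\e_\theta$ is a smooth steady solution to
the Euler equations. We first allow the force to depend on $\nu$.

\begin{theorem}\label{T:Thick}
Let $u^0=r\e_\theta$, let $1/3<\sigma<1/2$, and let
$\nu^{\sigma-1}\le\alpha\le\infty$. For every $N$ and all small $\nu$
there is a smooth force $f$, vanishing near $t=0$, with
$\norm f_{C^N}\le\nu^N$, for which the solution to \eqref{e:NS},
\eqref{e:BC} is bounded, is smooth for $0<t\le1$, and has the following
properties. For $4\nu^{1-2\sigma}\le t\le1$,
\[
 \norm{u(t)-u^0}_{L^2}^2\approx\nu^\sigma t,\qquad
 \cE(u,t)\gtrsim\nu^\sigma t.
\]
At these times $\abs{u-u^0}\gtrsim1$ at every point within distance
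$\nu^\sigma t$ of $\Gamma$, and the wall stress satisfies
$-2\nu D(u)\mathbf n\cdot\e_\theta\gtrsim\nu^\sigma$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{T:Realize} to the mean flow of
Lemma~\ref{L:Admissible}. Then $u-u^0$ is the sum of $-rw\e_\theta$ and
a field that is uniformly $o(1)$ and supported in $1/2<Y<\tau$. The
times in question are those with $\tau\ge4$, and $d\tau=\nu^\sigma t$.
Since $Y\le(1-r)/d$, the assertions about $u-u^0$ follow from
Lemma~\ref{L:Flux}.

For $Y\le1/2$ and $\tau\ge2$ we have $u=r\Theta\e_\theta$ and
$-\prt_r\Theta\gtrsim1/d$. So the wall stress and the rate of
dissipation in this sublayer are both $\gtrsim\nu/d=\nu^\sigma$.
\end{proof}

To obtain one force for a whole sequence of viscosities, we let the
force designed for a smaller viscosity act earlier.

\begin{lemma}\label{L:OneForce}
Fix $u^0$, a function $\alpha(\nu)$, and exponents $\sigma_n$ in
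$(0,1)$. Suppose that for every $n$, every $N$, every $t_*$ in $(0,1]$,
and all sufficiently small $\nu$, there is a bounded Leray-Hopf solution
such that
\[
 \norm{u(t_*)-u^0}_{L^2}^2\ge\nu^{\sigma_n},\qquad
 \cE(u,t_*)\ge\nu^{\sigma_n},
\]
whose force is smooth, vanishes near $t=0$, and has $C^N$-norm at most
$\nu^N$.

Then every neighborhood of zero in $C^\infty(\ol\Omega\times[0,1])$
contains a force $f$ with the following property. There are
$\nu_n\to0$ and $t_n\to0$ such that $\abs f\le\nu_n$ for $t\le t_n$,
and every Leray-Hopf solution with viscosity $\nu_n$ and force $f$
satisfies
\[
 \norm{u(t_n)-u^0}_{L^2}^2\ge\tfrac14\nu_n^{\sigma_n},\qquad
 \cE(u,t_n)\ge\tfrac14\nu_n^{\sigma_n}.
\]
\end{lemma}

\begin{proof}
Let the neighborhood contain the ball of radius $\eta_0\le1$ in
$C^{N_0}$. We choose $t_n$, $\nu_n$, a solution $u_n$ with force $f_n$,
and a tolerance $\eta_n$, by induction and in that order.

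Take $t_1=1/2$. For $n>1$ take $t_n<t_{n-1}/2$ so small that
$f_1,\dots,f_{n-1}$ vanish on $[0,2t_n]$. Let $\chi_n(t)$ be a cutoff
equal to $1$ for $t\le t_n$ and to $0$ for $t\ge2t_n$. Apply the
hypothesis with $t_*=t_n$ and $N=N_0+n+1$, taking $\nu_n<1/n$ so small
that
\[
 \norm{\chi_nf_n}_{C^{N_0+n}}
 \le2^{-n}\min\{\nu_n,\eta_0,\dots,\eta_{n-1}\}.
\]
By Lemma~\ref{L:Stable} there is an $\eta_n\le\nu_n$ such that, if $f_n$
is changed by at most $\eta_n$ on $[0,t_n]$, every resulting solution
$u$ satisfies
\[
 \norm{(u-u_n)(t_n)}_{L^2}^2+\cE(u-u_n,t_n)\le\tfrac14\nu_n^{\sigma_n}.
\]

The series $f=\sum_n\chi_nf_n$ converges in $C^\infty$ to an element of
the given neighborhood. On $[0,t_n]$ we have
$f-f_n=\sum_{j>n}\chi_jf_j$, which is at most $\eta_n$ in absolute
value. Since $\cE(\cdot,t_n)^{1/2}$ is a seminorm, the triangle
inequality completes the proof.
\end{proof}

\begin{theorem}\label{T:Fixed}
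Let $u^0=r\e_\theta$ and $\alpha=\nu^{-\beta}$, where
$1/2<\beta\le\infty$ and $\beta=\infty$ means no-slip conditions. Let
$\sigma_*=\max\{1-\beta,1/3\}$. Every neighborhood of zero in
$C^\infty(\ol\Omega\times[0,1])$ contains a force $f$ for which the
following hold. The Euler equations with data $u^0$ and $f$ have a
smooth solution $\ol u$ on $[0,1]$. There is a sequence $\nu_n\to0$ such
that all Leray-Hopf solutions $u_n$ with viscosity $\nu_n$ and the same
data satisfy
\[
 \sup_{t\le1}\norm{u_n(t)-\ol u(t)}_{L^2}^2\ge\nu_n^{\sigma_*+o(1)},
 \qquad \cE(u_n,1)\ge\nu_n^{\sigma_*+o(1)}.
\]
If $\beta\le2/3$, both quantities are equal to $\nu_n^{1-\beta+o(1)}$.
\end{theorem}

\begin{proof}
Let $\sigma_n<1/2$ decrease strictly to $\sigma_*$. For
$\sigma_*<\sigma<\sigma_n$ we have $\alpha\ge\nu^{\sigma-1}$. So
Theorem~\ref{T:Thick} verifies the hypothesis of
Lemma~\ref{L:OneForce}.

If the neighborhood is small, the classical theory of the Euler
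equations in Sobolev spaces \cite{T} gives a smooth solution $\ol u$ on
$[0,1]$ near the steady solution $u^0$. Since $D(u^0)=0$, the energy
estimate gives
\[
 \norm{\ol u(t_n)-u^0}_{L^2}\le\int_0^{t_n}\norm f_{L^2}\lesssim\nu_n.
\]
The lower bounds now follow from Lemma~\ref{L:OneForce}. The matching
upper bounds for $\beta\le2/3$ are given by \eqref{e:Upper}.
\end{proof}

\section{Unbounded Vorticity}\label{S:Rough}

\noindent In Section~\ref{S:VV} the wall had to create the strong shear
on which the waves grow. If the vorticity is unbounded, such shear is
present from the start, on scales far larger than any viscous one. For
$0<h<1$ let
\begin{equation}\label{e:RoughData}
 u^0=r\Theta^0\e_\theta,\qquad\Theta^0=1+(1-r^2)^h.
\end{equation}
This is a steady planar solution to the Euler equations. It lies in
$C^h(\ol\Omega)$, and its vorticity lies in $L^p$ for $p<1/(1-h)$.

\begin{theorem}\label{T:Rough}
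Let $u^0$ be given by \eqref{e:RoughData}, and let
$\alpha(\nu)\in[0,\infty]$ be arbitrary. Every neighborhood of zero in
$C^\infty(\ol\Omega\times[0,1])$ contains a force $f$ such that, along a
sequence $\nu_n\to0$, all Leray-Hopf solutions satisfy
\[
 \cE(u_n,1)\ge\nu_n^{o(1)}.
\]
\end{theorem}

\begin{proof}
Fix $t_*$ in $(0,1]$ and a small $\eps_1>0$. Constants may depend on
both. We use a single box, with
\[
 L=\nu^{\eps_1},\quad r_1=1-4L,\quad t_1=t_*/2,\quad T=t_*/8,\quad
 \gamma^2=L^{h-1}.
\]
Define $F$ as in (iii) of Definition~\ref{D:Admissible}, with $g_1$ a
small constant multiple of a fixed nonzero flat bump function. Let
$\Theta$ solve \eqref{e:Mean}. It is bounded by the maximum principle.
Properties (i), (iii), and (iv) hold with $\delta=L^{(1-h)/4}$.

To check (ii), define on the strip $L\le1-r\le7L$
\[
 \Theta^{(0)}=\Theta^0-\int_0^tr^{-3}\prt_r(r^2F),\qquad
 \Theta^{(j+1)}=\nu\int_0^t\cD\Theta^{(j)}.
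\]
For $j\ge1$, $\Theta^{(j)}$ and its derivatives with respect to
$L\prt_r$ and $\prt_t$ are $\lesssim L^h(\nu/L^2)^j$. The difference
$\Theta-\sum_{j\le n}\Theta^{(j)}$ is bounded, vanishes initially, and
solves the heat equation with the source $\nu\cD\Theta^{(n)}$. Compare
it with the supersolutions $\exp(2t-y/\sqrt\nu)$, where $y$ is the
distance to either side of the strip. For large $n$ we find that it is
smaller than any given power of $\nu$ on $3L/2\le1-r\le13L/2$. By
interior estimates, so are its derivatives on the box. Since
$-\prt_r\Theta^0\approx\gamma^2$ on the strip and $g_1$ is small, (ii)
follows.

Let $u$ be the solution given by Theorem~\ref{T:Realize}. It agrees with
$r\Theta\e_\theta$ at $t=0$, at $t=t_*$, and on $\Gamma$. The expansion
above gives $\norm{u(t_*)-u^0}_{L^2}^2\gtrsim L^{1+2h}$. Subtracting the
energy identity for \eqref{e:Mean} from that for $u$, we find that
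\begin{align*}
 \cE(u,t_*)&=\cE(r\Theta\e_\theta,t_*)
   +\int_0^{t_*}\!\!\int_\Omega rF\,\abs{\prt_r\Theta}+O(\nu^N)\\
  &\gtrsim\gamma^4L^3=L^{1+2h}.
\end{align*}
Because $\eps_1$ is arbitrary, Lemma~\ref{L:OneForce} applies with
$\sigma_n=1/(n+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CMR} T. Clopeau, A. Mikeli\'c, and R. Robert, \emph{On the
vanishing viscosity limit for the 2D incompressible Navier-Stokes
equations with the friction type boundary conditions}, Nonlinearity
\textbf{11} (1998).

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the
incompressible 3D-Euler equations with uniform
$C^{1,1/2-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{Dissipative
continuous Euler flows}, Invent. Math. \textbf{193} (2013).

\bibitem{Dem} J. Demmel, \emph{2D Navier-Stokes with viscosity-dependent
Navier slip: strong convergence for unbounded initial velocity},
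arXiv:2611.05212.

\bibitem{G} E. Grenier, \emph{On the nonlinear instability of Euler and
Prandtl equations}, Comm. Pure Appl. Math. \textbf{53} (2000).

\bibitem{GN} E. Grenier and T. T. Nguyen, \emph{$L^\infty$ instability
of Prandtl layers}, Ann. PDE \textbf{5} (2019).

\bibitem{HL} P. Hall and W. D. Lakin, \emph{The fully nonlinear
development of G\"ortler vortices in growing boundary layers}, Proc.
Roy. Soc. London Ser. A \textbf{415} (1988).

\bibitem{IP} D. Iftimie and G. Planas, \emph{Inviscid limits for the
Navier-Stokes equations with Navier friction boundary conditions},
Nonlinearity \textbf{19} (2006).

\bibitem{IS} D. Iftimie and F. Sueur, \emph{Viscous boundary layers for
the Navier-Stokes equations with the Navier slip conditions}, Arch.
Ration. Mech. Anal. \textbf{199} (2011).

\bibitem{Kato} T. Kato, \emph{Remarks on zero viscosity limit for
nonstationary Navier-Stokes flows with boundary}, Seminar on Nonlinear
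Partial Differential Equations, Springer, 1984.

\bibitem{K2006} J. P. Kelliher, \emph{Navier-Stokes equations with
Navier boundary conditions for a bounded domain in the plane}, SIAM J.
Math. Anal. \textbf{38} (2006).

\bibitem{LS} S. Leibovich and K. Stewartson, \emph{A sufficient
condition for the instability of columnar vortices}, J. Fluid Mech.
\textbf{126} (1983).

\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability
conditions in fluid dynamics}, Phys. Fluids A \textbf{3} (1991).

\bibitem{LMNT} M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig
Lopes, and M. Taylor, \emph{Vanishing viscosity limits and boundary
layers for circularly symmetric 2D flows}, Bull. Braz. Math. Soc.
\textbf{39} (2008).

\bibitem{LNP} M. C. Lopes Filho, H. J. Nussenzveig Lopes, and G. Planas,
\emph{On the inviscid limit for two-dimensional incompressible flow with
Navier friction condition}, SIAM J. Math. Anal. \textbf{36} (2005).

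\bibitem{Mae} Y. Maekawa, \emph{On the inviscid limit problem of the
vorticity equations for viscous incompressible flows in the half-plane},
Comm. Pure Appl. Math. \textbf{67} (2014).

\bibitem{Mal} W. V. R. Malkus, \emph{The heat transport and spectrum of
thermal turbulence}, Proc. Roy. Soc. London Ser. A \textbf{225} (1954).

\bibitem{P} M. Paddick, \emph{Stability and instability of Navier
boundary layers}, Differential Integral Equations \textbf{27} (2014).

\bibitem{SC} M. Sammartino and R. E. Caflisch, \emph{Zero viscosity
limit for analytic solutions of the Navier-Stokes equation on a
half-space, I and II}, Comm. Math. Phys. \textbf{192} (1998).

\bibitem{S} J. Serrin, \emph{The initial value problem for the
Navier-Stokes equations}, Nonlinear Problems, Univ. of Wisconsin Press,
1963.

\bibitem{T} R. Temam, \emph{On the Euler equations of incompressible
perfect fluids}, J. Funct. Anal. \textbf{20} (1975).

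\bibitem{VY} A. F. Vasseur and J. Yang, \emph{Boundary vorticity
estimates for Navier-Stokes and application to the inviscid limit}, SIAM
J. Math. Anal. \textbf{55} (2023).

\bibitem{WWX} X.-P. Wang, Y.-G. Wang, and Z. Xin, \emph{Boundary layers
in incompressible Navier-Stokes equations with Navier boundary
conditions for the vanishing viscosity limit}, Commun. Math. Sci.
\textbf{8} (2010).

\end{thebibliography}

\end{document}
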